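\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}\newcommand{\cA}{\mathcal A}\newcommand{\cP}{\mathcal P}
\newcommand{\g}{\mathfrak g}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\den}{den}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\im}{Im}\DeclareMathOperator{\disc}{disc}
\newtheorem{mainthm}{Theorem}\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Ordinary primes and unbounded denominators]{Ordinary primes of modular forms and a logarithmic unbounded denominators theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

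\begin{abstract}
We prove that every newform of weight $k\ge2$ and level $N$ is ordinary at a positive proportion of the primes, and that its least ordinary prime is at most a fixed power of $kN$. We also prove that a component of a logarithmic vector-valued modular form with integer Fourier coefficients is quasimodular for a congruence subgroup. This answers a question of Calegari, Dimitrov and Tang. Both theorems rest on one lower bound for denominators, obtained by comparing expansions at two cusps.
\end{abstract}
\maketitle

\section{Introduction}

Write $\tau=x+iy\in\HH$, $q=e^{2\pi i\tau}$, $D=q\,d/dq$ and $\Gamma=\SL_2(\Z)$.

Bringmann and Kane \cite{BK} study the regularized Petersson product on meromorphic cusp forms of weight $k$. On the forms without residues, they show that its degenerate part consists of the derivatives $D^{k-1}h$, with $h$ of weight $2-k$. If $h$ has integer coefficients, then the $n$th coefficient of $D^{k-1}h$ is divisible by $n$. Does this divisibility characterize the degenerate part?

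For a Hecke eigenform $\sum a_nq^n$, answering this means ruling out that $p$ divides $a_p$ for almost every prime $p$. That is the old problem of the existence of ordinary primes. We solve it, and then prove a general theorem on integral $q$-expansions which answers the question above.

\subsection{Ordinary primes}
Let $f=\sum a_nq^n$ be a normalized cuspidal newform of weight $k\ge2$, level $N$ and any character, with coefficient field $K_f$. A prime $p\nmid N$ is \emph{ordinary} for $f$ if $a_p$ is a unit at some prime of $K_f$ above $p$. When $K_f=\Q$ this means $p\nmid a_p$. These are the good primes at which $f$ can be placed in a Hida family.

The previously known results are as follows.
\begin{itemize}
\item A form with complex multiplication (CM) is ordinary at the good primes that split in its CM field.
\item For a non-CM form of weight $2$ or $3$, the ordinary primes have density one; see Serre \cite{Se} and Gee \cite[Lemma 3.2]{Ge}. The proof uses the boundedness of $a_p/p$, which fails for $k\ge4$.
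\item For non-CM forms of weight $k\ge4$, density one is expected \cite{Go}. In 2024 not one such form was known to have infinitely many ordinary primes \cite{Zu}.
\item The very recent preprint \cite{Ram} shows that the ordinary primes of Ramanujan's $\Delta$ have lower density greater than $1/500$.
\end{itemize}
To our knowledge, it was not known that every newform has even one ordinary prime.

\begin{mainthm}\label{A}
There is an effective absolute constant $A$ with the following property. For every newform $f$ of weight $k\ge2$, level $N$ and arbitrary character, and every $X\ge(kN)^A$,
\[
\#\{p\le X:\ p\text{ is ordinary for }f\}\ \ge\ (kN)^{-A}\,\frac{X}{\log X}.
\]
In particular, the ordinary primes of $f$ have positive lower density, and the least of them is at most $(kN)^A$.
\end{mainthm}

We do not obtain density one, nor ordinarity at all the places above $p$ at once. Our constants are not optimized, and for $\Delta$ our density is much smaller than that of \cite{Ram}.

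\subsection{Unbounded denominators with logarithmic monodromy}
Calegari, Dimitrov and Tang \cite{CDT} proved the unbounded denominators conjecture: a modular form of integer weight for a finite-index subgroup of $\Gamma$, holomorphic on $\HH$, meromorphic at the cusps and lying in $\Z[[q^{1/N}]]$, is modular for a congruence subgroup. In \cite[\S7.3]{CDT} they extend this to vector-valued forms whose monodromy at the cusp is semisimple.

Without semisimplicity one has the \emph{logarithmic} vector-valued modular forms of Knopp and Mason \cite{KM}. Question 7.4.3 of \cite{CDT} asks whether a component of such a form with integer coefficients must be a weakly holomorphic quasimodular form for a congruence subgroup. We show that it must, even if subexponential denominators are allowed. A \emph{half-strip} is a set $\{|x|\le x_0,\ y\ge y_0\}$ with $y_0>0$.

\begin{mainthm}\label{B}
Let $F=\sum_{n\ge n_0}a_nq^{n/N}$ be holomorphic on $\HH$, with $a_n\in\Q$, and let $k\in\Z$. Suppose that:
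\begin{enumerate}
\item the functions $F|_k\gamma$ $(\gamma\in\Gamma)$ span a finite-dimensional space, and for some $C$ each of them is $O(e^{Cy})$ on every half-strip;
\item the least common denominator of $a_{n_0},\dots,a_n$ is $e^{o(n)}$; for example, all $a_n\in\Z$.
\end{enumerate}
Then $F$ is a finite sum of terms $hE_2^m$, where $m\ge0$ and $h$ is a weakly holomorphic modular form of integer weight for a congruence subgroup.
\end{mainthm}

The last step of the proof of Theorem \ref{B} uses the theorem of \cite{CDT}. The proof of Theorem \ref{A} does not use it.

\subsection{Consequences}
A modular form $\sum a_nq^{n/N}$ is \emph{magnetic} if $a_n\in n\Z$ for all $n$. There are magnetic forms with nonzero residues, such as $\Delta/E_4^2$ \cite{LN,PZ}. A folklore conjecture, recorded in \cite{PZ,BDM}, says that there are no holomorphic ones.

\begin{corollary}\label{mag}
Let $f$ be a magnetic meromorphic modular form of weight $k\ge2$ for a finite-index subgroup of $\Gamma$, and suppose that $f(\tau)\,d\tau$ has no residues in $\HH$. Then $f=D^{k-1}h$ for a meromorphic modular form $h$ of weight $2-k$ on the same group. In particular, no nonzero holomorphic modular form of weight $k\ge2$ is magnetic.
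\end{corollary}

In the notation of \cite{BK}, every magnetic element of $S_{2k}\oplus\mathbb D_{2k}$ therefore lies in the degenerate part $D^{2k-1}(\mathbb S_{2-2k})$.

\begin{corollary}\label{cy}
Let $Y$ be a rigid Calabi--Yau threefold over $\Q$. For a set of primes $p$ of positive lower density, Frobenius acts bijectively on $H^3(Y_p,\mathcal O)$, where $Y_p$ is the reduction of $Y$.
\end{corollary}

\begin{corollary}\label{voa}
The conclusion of Theorem \ref{B} holds for the character of every simple module of a $C_2$-cofinite vertex operator algebra $\bigoplus_{n\ge0}V_n$. It also holds for every solution in $\Z((q^{1/N}))$ of a monic modular linear differential equation of integer weight.
\end{corollary}

For rational vertex operator algebras the congruence property is a theorem of Dong, Lin and Ng \cite{DLN}. Corollary \ref{voa} needs no rationality. By \cite{AK}, its second part covers the characters of quasi-lisse vertex operator algebras of rational central charge.

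\subsection{The method}
The denominators of $I(\tau)=\sum a_nq^n/n$ come essentially from the ordinary primes. This series has radius of convergence exactly $1$, which is the borderline case where the usual algebraicity criteria say nothing.

We gain a little from the cusp $0$. The expansions there of all the dilates $I(n\tau)$ involve \emph{the same} transcendental constants, although the dilates are algebraically independent functions. So a polynomial in a few dilates, with small integer coefficients, can be made to vanish to high order at $0$. Jensen's inequality then makes its leading coefficient at $\infty$ exponentially small, and this forces large denominators.

For Theorem \ref{B}, the same inequality shows that the dilates of $F$ generate a field of finite transcendence degree. We deduce that $\SL_2(\Q)$ acts on the Lie algebra of the monodromy group, and this determines the group.

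The link between ordinary primes and the denominators of $a_n/n$ also underlies \cite{Ram}, which estimates a determinant of Fourier coefficients. We know that preprint only from its abstract and introductory statements, and we use nothing from it. Our auxiliary function is in the tradition of \cite{BDGP,Ne,An1}. The idea of multiplying a counterexample by the substitutions $\tau\mapsto n\tau$ appears in \cite{CDT}.

\section{A lower bound for denominators}

Let $\cA$ be the ring of holomorphic functions $F$ on $\HH$ such that the $F\circ\gamma$ $(\gamma\in\Gamma)$ span a finite-dimensional space and are each bounded on every half-strip. It is stable under composition with any $\beta\in\GL_2^+(\Q)$, because $\beta\Gamma$ lies in finitely many cosets $\Gamma\beta'$ with $\beta'$ upper triangular.

For a family of power series with algebraic coefficients, $\den_X$ denotes the least positive integer whose product with each coefficient of index at most $X$ is an algebraic integer. A superscript $\sigma$ means that the embedding $\sigma$ is applied to the coefficients. We write $F^\alpha=F_1^{\alpha_1}\cdots F_r^{\alpha_r}$ and $|\alpha|=\sum\alpha_\mu$.

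\begin{proposition}\label{key}
Let $s,\nu\ge1$ be integers and put $r=s+3$. There is an effective constant $A_0=A_0(s,\nu)$ with the following property. Let $B\ge2$ be an integer, $K\subset\C$ a number field of degree at most $B$, and $F_1,\dots,F_r\in K[[q]]$. Assume the following, where $\sigma$ runs over all embeddings $K\to\C$.
\begin{enumerate}
\item[(H1)] Each $F_\mu^\sigma$ converges on $\HH$, and $|F_\mu^\sigma(\tau)|\le e^{B/y}$ for $0<y\le1$.
\item[(H2)] The $F_\mu$ lie in $\cA$ and are algebraically independent over $\C(j)$. For each $\ell\ge1$, the vector-valued functions $(F^\alpha\circ\gamma)_{|\alpha|=\ell}$ $(\gamma\in\Gamma)$ span a space of dimension at most $(B\ell)^\nu$.
\item[(H3)] There are a positive integer $M\le B$, series $G_{\mu,a,b}\in K[[u]]$, and complex numbers $\kappa_{\sigma,a}$ with $|\kappa_{\sigma,a}|\le e^B$, such that
\[
F_\mu^\sigma(-1/\tau)=\sum_{a=1}^s\sum_{b=0}^B\kappa_{\sigma,a}\,(2\pi i\tau)^b\,G_{\mu,a,b}^\sigma(e^{2\pi i\tau/M})\qquad(y\ge B^2).
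\]
For all $n\ge0$, the $n$th coefficient of each $G^\sigma_{\mu,a,b}$ has absolute value at most $e^{B(n+1)}$, and the family of all $G_{\mu,a,b}$ has $\den_n\le e^{B(n+1)}$.
\end{enumerate}
Then $\log\den_X(F_1,\dots,F_r)\ge B^{-A_0}X$ for all $X\ge B^{A_0}$.
\end{proposition}

We use Siegel's lemma in the following form \cite[Lemme 1.3.1]{Wa}. Consider $n_0$ homogeneous linear equations in $n_1$ unknowns, with coefficients in $\mathcal O_K$ whose conjugates all have absolute value at most $Q\ge1$. If $\eta=[K:\Q]n_0/n_1\le1/2$, there is a nonzero solution in rational integers of absolute value at most $(3n_1Q)^{2\eta}$.

\begin{proof}
Let $C_0$ be a large integer, to be chosen in terms of $s$ and $\nu$. Implied constants depend only on $s$ and $\nu$, and not on $C_0$. Put
\[
L=C_0B^4,\qquad \ell=L^2,\qquad \varepsilon=L^{-6\nu}.
\]
Let $W\ge L^{6\nu+3}$ be an integer and put $T=LW$. Then
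\begin{equation}\label{par}
B\ell/\varepsilon\le W,\qquad 1/\varepsilon\ge2B^2 .
\end{equation}
For $0\le h\le W$ let $P_h=\Delta^hE_4^{3(W-h)}\in\Z[[q]]$, a modular form of weight $12W$. The auxiliary function is
\[
\Phi=\sum_{h=0}^W\sum_{|\alpha|=\ell}c_{h,\alpha}P_hF^\alpha,\qquad c_{h,\alpha}\in\Z .
\]

\emph{Step 1: vanishing at the cusp $0$.}
Take indeterminates $Y_1,\dots,Y_s,Z$ and put
\[
\mathcal F_\mu=\sum_{a,b}Y_aZ^bG_{\mu,a,b}(u),\qquad
\Psi(u,Y,Z)=\sum_{h,\alpha}c_{h,\alpha}P_h(u^M)\mathcal F^\alpha ,
\]
where $P_h(u^M)$ means that $u^M$ is substituted for $q$. By (H3),
\begin{equation}\label{flip}
\Phi^\sigma(-1/\tau)=\tau^{12W}\,\Psi^\sigma(e^{2\pi i\tau/M},\kappa_\sigma,2\pi i\tau)\qquad(\im\tau\ge B^2).
\end{equation}
We require that $\Psi\equiv0\pmod{u^T}$, identically in $Y$ and $Z$. The series $\Psi$ is homogeneous of degree $\ell$ in $Y$ and has degree at most $B\ell$ in $Z$. So the numbers of equations and unknowns satisfy
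\[
n_0\le T(\ell+1)^{s-1}(B\ell+1)\ll BT\ell^s,\qquad
n_1=(W+1)\binom{\ell+s+2}{s+2}\gg W\ell^{s+2}.
\]
Thus $\eta\ll B^2L^{-3}$, and $\eta\le1/2$ when $C_0$ is large. Also $\log n_1\ll W$.

Put $\varrho=e^{-2B}$. For a series in $u,Y,Z$, let $\|\cdot\|$ be the sum of the absolute values of its terms at $u=\varrho$, $Y_a=Z=1$. This norm is submultiplicative. We have $\|\mathcal F_\mu^\sigma\|\le e^{O(B)}$ and $\|P_h(u^M)\|\le e^{O(W)}$. By \eqref{par},
\[
\|P_h(u^M)(\mathcal F^\alpha)^\sigma\|\le e^{O(W)}.
\]
The coefficients of our equations therefore have conjugates of absolute value at most $e^{2BT+O(W)}$. They have a common denominator at most $e^{B\ell T}$. Siegel's lemma applies with $\log Q\ll B\ell T$. It gives integers $c_{h,\alpha}$, not all zero, with
\begin{equation}\label{height}
\log\max|c_{h,\alpha}|\ll B^2L^{-3}\cdot B\ell T=B^3W,
\qquad\text{and so}\qquad \|\Psi^\sigma\|\le e^{O(B^3W)}.
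\end{equation}

\emph{Step 2: the order of vanishing at $\infty$.}
We have $\Phi/\Delta^W=\sum c_{h,\alpha}j^{W-h}F^\alpha$, so $\Phi\ne0$ by (H2). Write $\Phi=\xi q^m+\cdots$ with $\xi\in K^\times$.

By (H2), the functions $\Phi|_{12W}\gamma=\sum c_{h,\alpha}P_h\cdot(F^\alpha\circ\gamma)$ span a space of dimension $R\le(B\ell)^\nu\le L^{3\nu}$. Let $\mathcal W\neq0$ be the Wronskian, with respect to $\tau$, of a basis containing $\Phi$. It transforms under $\Gamma$ with weight $R(12W+R-1)$ and a character. The character has order dividing $12$, since $\Gamma^{\rm ab}\cong\Z/12\Z$.

The basis elements are bounded on half-strips, and by Cauchy's estimate so are their derivatives. The column belonging to $\Phi$ is $O(|q|^m)$. Hence $\mathcal W^{12}$ is a nonzero modular form of level one which vanishes to order at least $12m$ at $\infty$. The valence formula gives
\begin{equation}\label{zero}
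m\le \frac{R(12W+R-1)}{12}\le R^2W\le W/\varepsilon .
\end{equation}

\emph{Step 3: estimates on the line $y=\varepsilon$.}
On this line $|E_4|\ll\varepsilon^{-4}$ and $|\Delta|\ll\varepsilon^{-6}$. By (H1), \eqref{par} and \eqref{height},
\begin{equation}\label{all}
\log|\Phi^\sigma(x+i\varepsilon)|\le C_1(B^3+\log L)W\qquad(x\in\mathbb R),
\end{equation}
where $C_1$ depends only on $s$ and $\nu$.

Now let $|x|\le\varepsilon$, and put $\tau'=-1/(x+i\varepsilon)$ and $u=e^{2\pi i\tau'/M}$. Then
\[
B^2\le\frac1{2\varepsilon}\le\im\tau'\le|\tau'|\le\frac1\varepsilon,
\qquad
\frac{|u|}\varrho\le e^{2B-\pi/(B\varepsilon)}\le e^{-1/(B\varepsilon)} .
\]
Since $u^T$ divides $\Psi^\sigma$, formula \eqref{flip} gives
\[
|\Phi^\sigma(x+i\varepsilon)|\le\varepsilon^{-12W}\,e^{B\ell}\,(2\pi/\varepsilon)^{B\ell}\,\|\Psi^\sigma\|\,(|u|/\varrho)^T .
\]
After enlarging $C_1$, we obtain
\begin{equation}\label{near}
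\log|\Phi^\sigma(x+i\varepsilon)|\le C_1(B^3+\log L)W-\frac{T}{B\varepsilon}\qquad(|x|\le\varepsilon).
\end{equation}

\emph{Step 4: conclusion.}
Apply Jensen's inequality to $\Phi^\sigma/q^m$ on the circle $|q|=e^{-2\pi\varepsilon}$. The interval in \eqref{near} has length $2\varepsilon$, and $T/B=C_0B^3W$. So \eqref{zero}, \eqref{all} and \eqref{near} give
\begin{align*}
\log|\sigma\xi|&\le2\pi m\varepsilon+\int_{-1/2}^{1/2}\log|\Phi^\sigma(x+i\varepsilon)|\,dx\\
&\le\bigl(2\pi+C_1(B^3+\log(C_0B^4))-2C_0B^3\bigr)W .
\end{align*}
Choose $C_0$ so that this is at most $-W$ for every $B\ge2$.

The number $\den_m(F_1,\dots,F_r)^\ell\,\xi$ is a nonzero algebraic integer, so one of its conjugates has absolute value at least $1$. Hence
\[
\log\den_m(F_1,\dots,F_r)\ge W/\ell .
\]
Given $X\ge L^{12\nu+3}$, take $W=\lfloor\varepsilon X\rfloor$. Then $m\le X$ by \eqref{zero}, and so $\log\den_X\ge X/(2L^{6\nu+2})$. Since $L=C_0B^4$ and $B\geq 2$, the proposition follows.
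\end{proof}

\section{Proof of Theorem \ref{A}}

Put $K=K_f$. We use the following standard facts about newforms; see \cite[\S4.6]{Mi}, \cite{Sh} and \cite{De}.
\begin{itemize}
\item The $a_n$ lie in $\mathcal O_K$ and are multiplicative.
\item The $f^\sigma$ are linearly independent newforms of weight $k$ and level $N$, and $|\sigma a_n|\le2n^{k/2}$.
\item The field $K$ is totally real or CM. So complex conjugation preserves $K$ and commutes with every $\sigma$.
\item There are constants $w_\sigma$ with $|w_\sigma|=N^{-k/2}$ and
\begin{equation}\label{fricke}
f^\sigma(-1/\tau)=w_\sigma\tau^k\sum_{n\ge1}\sigma(\bar a_n)e^{2\pi in\tau/N}.
\end{equation}
\end{itemize}
By the valence formula, a nonzero element of $S_k(\Gamma_1(N))$ vanishes to order at most $kN^2$ at $\infty$. In particular $[K:\Q]\le kN^2$.

Define
\[
I(\tau)=\sum_{n\ge1}\frac{a_n}nq^n,\qquad F_t(\tau)=I(t\tau)-I(\tau)\quad(t\in\{2,3,4,6\}).
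\]
We check that these four series satisfy the hypotheses of Proposition \ref{key} with $s=1$, $\nu=6$ and $B=(kN)^{O(1)}$. Implied constants in this section are absolute.

\subsection*{Hypothesis (H1)}
From $n^k\le k!\,y^{-k}e^{ny}$ we get $|I^\sigma(\tau)|\le k!\,y^{-k-1}$ for all $y>0$. This implies (H1).

\subsection*{Hypothesis (H3)}
Put $z=2\pi i\tau$ and $\kappa_\sigma=w_\sigma(2\pi i)^{2-k}$. By \eqref{fricke},
\[
\frac{d}{dz}\,I^\sigma(-1/\tau)=\kappa_\sigma z^{k-2}\sum_{n\ge1}\sigma(\bar a_n)e^{nz/N}.
\]
Integrating, we find a constant $c_\sigma$ with
\[
I^\sigma(-1/\tau)=c_\sigma+\kappa_\sigma\sum_{b=0}^{k-2}(-1)^{k-b}\frac{(k-2)!}{b!}\,z^b\sum_{n\ge1}\sigma(\bar a_n)\Bigl(\frac Nn\Bigr)^{k-1-b}e^{nz/N}.
\]
The function $I^\sigma(-t/\tau)$ is given by the same formula with $z/t$ in place of $z$. So $c_\sigma$ cancels in $F_t^\sigma(-1/\tau)$, and we get an expansion as in (H3) with $s=1$ and $M=12N$.

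In the resulting series $G$, the coefficient of $u^n$ has conjugates of absolute value at most $4\,k!\,N^kn^{k/2}$. The coefficients of index at most $n$ have the common denominator $12^k\operatorname{lcm}(1,\dots,n)^k=e^{O(k(n+1))}$. This proves (H3).

\subsection*{Hypothesis (H2)}
The functions $g_t=DF_t=tf(t\tau)-f(\tau)$ are linearly independent cusp forms of weight $k$ on $\Gamma'=\Gamma_1(12N)$. For $\gamma\in\Gamma$ with bottom row $(c,d)$,
\[
F_t(\gamma\tau)=e_t(\gamma)+2\pi i\int_{i\infty}^\tau(g_t|_k\gamma)(v)\,(cv+d)^{k-2}\,dv,
\]
where $e_t(\gamma)$ is a constant. Hence $F_t\in\cA$.

As $\gamma$ runs over one coset in $\Gamma'\backslash\Gamma$, the vector $(F^\alpha\circ\gamma)_{|\alpha|=\ell}$ is a polynomial of degree at most $k\ell$ in the six numbers $c,d,e_t(\gamma)$, whose coefficients are fixed vector-valued functions. So the span in (H2) has dimension at most $(12N)^2(k\ell+1)^6\le(B\ell)^6$.

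It remains to prove algebraic independence. Let $V$ be the dual of the space of polynomials of degree at most $k-2$. It is an irreducible representation of $\SL_2(\C)$. Define $J(\tau)\in V^4$ by
\[
J(\tau)_t(P)=2\pi i\int_{i\infty}^\tau g_t(v)P(v)\,dv .
\]
For $\gamma\in\Gamma'$ we have $J(\gamma\tau)=\gamma J(\tau)+\omega(\gamma)$, where the components of $\omega$ are the period cocycles of the $g_t$. Let $H$ be the Zariski closure of the group $\{(\omega(\gamma),\gamma):\gamma\in\Gamma'\}$ in $V^4\rtimes\SL_2(\C)$. It maps onto $\SL_2(\C)$, so $H\cap V^4$ is a subrepresentation of $V^4$.

Suppose this subrepresentation is proper. Then it is killed by a nonzero map $(v_t)\mapsto\sum\lambda_tv_t$ with $\lambda_t\in\C$. So the period cocycle of $\sum\lambda_tg_t$ extends to an algebraic cocycle $\SL_2(\C)\to V$, which is a coboundary by complete reducibility. The Eichler--Shimura map $S_k(\Gamma')\to H^1(\Gamma',V)$ is injective \cite[Ch.~8]{Sh}. Hence $\sum\lambda_tg_t=0$, a contradiction.

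So $H\supset V^4$, and for each $\tau$ the points $J(\gamma\tau)$ $(\gamma\in\Gamma')$ are Zariski dense in $V^4$. Evaluating at $P=1$, the points $(F_t(\gamma\tau))_t$ are Zariski dense in $\C^4$. Since $j(\gamma\tau)=j(\tau)$, the $F_t$ satisfy no nonzero polynomial relation over $\C[j]$. This proves (H2).

\subsection*{Counting primes}
The common denominator of the $F_t$ up to index $X$ divides $\den_X(I)$. Proposition \ref{key} therefore gives an effective absolute constant $A_1$ with
\begin{equation}\label{lower}
\log\den_X(I)\ge(kN)^{-A_1}X\qquad\bigl(X\ge(kN)^{A_1}\bigr).
\end{equation}

On the other hand, $\den_X(I)$ divides $\operatorname{lcm}(1,\dots,\lfloor X\rfloor)$, so each prime contributes a factor at most $X$ to it. Suppose that $p>\sqrt X$, that $p\nmid N\disc K$, and that $p$ is not ordinary. Then $a_p\in p\mathcal O_K$. If $n=pn'\le X$, then $p\nmid n'$, so $a_n/n=(a_p/p)(a_{n'}/n')$ is integral at $p$. Thus $p\nmid\den_X(I)$. Writing $\pi_f(X)$ for the number of ordinary primes up to $X$, we get
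\begin{equation}\label{upper}
\log\den_X(I)\le\bigl(\pi_f(X)+\sqrt X+\log_2|N\disc K|\bigr)\log X .
\end{equation}

Finally, the $a_n$ with $n\le kN^2$ span $K$ over $\Q$. Indeed, if $\beta\in K$ and $\operatorname{Tr}(\beta a_n)=0$ for all these $n$, then $\sum_\sigma\sigma(\beta)f^\sigma=0$, so $\beta=0$. Hence $\disc K$ divides the discriminant of a basis chosen among these $a_n$. The bound $|\sigma a_n|\le 2n^{k/2}$ then gives $\log|\disc K|\le(kN)^{O(1)}$. Theorem \ref{A} follows from \eqref{lower} and \eqref{upper}. \qed

\section{Functions whose dilates have finite transcendence degree}

Let $\mathcal M$ be the field of meromorphic functions on $\HH$, with the derivation $\partial=d/dj$. The group $\GL_2^+(\Q)$ acts on $\mathcal M$ by $\rho(\beta)h=h\circ\beta^{-1}$.

Let $U\subset\cA$ be a finite-dimensional $\Gamma$-stable space. As multivalued functions of $j$, its elements are holomorphic away from $0,1728,\infty$ and bounded in sectors at these points. By the classical theorem of Riemann and Fuchs, $U$ is the full solution space of a Fuchsian differential equation over $\C(j)$, with monodromy group $\rho(\Gamma)|_U$. Its Picard--Vessiot field $E_U\subset\mathcal M$ is generated over $\C(j)$ by the elements of $U$ and their derivatives.

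We use two facts from differential Galois theory \cite[Theorems 5.8 and 1.27]{PS}.
\begin{itemize}
\item The Galois group of $E_U/\C(j)$ is the Zariski closure of $\rho(\Gamma)|_U$ in $\GL(U)$ (Schlesinger's theorem).
\item Its Lie algebra is the space of $\C(j)$-linear derivations of $E_U$ that commute with $\partial$.
\end{itemize}

The next lemma is well known (see \cite{St}); we include the short proof.

\begin{lemma}\label{stein}
Every finite-dimensional complex representation $\phi$ of the abstract group $\SL_2(\Q)$ is the restriction of an algebraic representation of $\SL_2(\C)$.
\end{lemma}

\begin{proof}
Let $n=\dim\phi$, and let $u(t)$ and $v(t)$ be the upper and lower unipotent matrices with entry $t\in\Q$. The element $u(t)$ is conjugate to $u(t)^4$. So the eigenvalues of $\phi(u(t))$ have order dividing $e=4^{n!}-1$. Since $u(t)=u(t/e)^e$, the matrix $\phi(u(t))$ is unipotent. Its logarithm is additive in $t$, so $\phi(u(t))$ is polynomial in $t$. The same holds for $\phi(v(t))$.

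For $c\ne0$ we have
\[
\begin{pmatrix}a&b\\c&d\end{pmatrix}=u\Bigl(\frac{a-1}c\Bigr)\,v(c)\,u\Bigl(\frac{d-1}c\Bigr).
\]
So $\phi$ agrees with a regular map on the rational points of the open set $c\neq0$, and likewise on each rational translate of this set. These translates cover $\SL_2$. Since rational points are Zariski dense, the maps glue to an algebraic homomorphism.
\end{proof}

\begin{proposition}\label{rigid}
Let $F\in\cA$, and suppose that the functions $F(n\tau)$ $(n\ge1)$ generate a field of finite transcendence degree over $\C(j)$. Then $F$ lies in a finite-dimensional $\Gamma$-stable space $U\subset\cA$ on which some finite-index normal subgroup $\Gamma'\subset\Gamma$ acts through an algebraic representation $\psi:\SL_2(\C)\to\GL(U)$.
\end{proposition}

\begin{proof}
\emph{Step 1: a field stable under $\SL_2(\Q)$.}
Let $E_0$ be the algebraic closure of $\C(j)$ in $\mathcal M$. By the modular equations, $E_0$ is stable under $\GL_2^+(\Q)$. By the chain rule,
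\begin{equation}\label{chain}
\rho(\beta)\,\partial\,\rho(\beta)^{-1}\in E_0^\times\,\partial\qquad(\beta\in\GL_2^+(\Q)).
\end{equation}
For $S\subset\mathcal M$, let $\langle S\rangle$ be the algebraic closure in $\mathcal M$ of the differential field generated by $S$ over $E_0$. It is stable under $\partial$, and \eqref{chain} gives $\rho(\beta)\langle S\rangle=\langle\rho(\beta)S\rangle$.

For $h\in\cA$, the span of $\rho(\Gamma'')h$ is the same for all sufficiently small finite-index subgroups $\Gamma''\subset\Gamma$. Call this span $U(h)$. Since $\GL_2^+(\Q)$ commensurates $\Gamma$, we have $U(\rho(\beta)h)=\rho(\beta)U(h)$.

Write $F_t(\tau)=F(t\tau)$ for $t\in\Q_{>0}$, and put
\[
\cP=\Bigl\langle\,\bigcup_{t\in\Q_{>0}}U(F_t)\Bigr\rangle .
\]
This field is stable under all rational dilations.

A dilation carries any finite set of the $F_t$ to a set with integer indices. So the $F_t$ have finite transcendence degree over $E_0$. Choose $t_1=1,t_2,\dots,t_n$ such that every $F_t$ is algebraic over $\C(j,F_{t_1},\dots,F_{t_n})$. Apply the elements of a small finite-index subgroup to an algebraic equation for $F_t$. This shows that $U(F_t)$ is algebraic over the field generated by $j$ and the $U(F_{t_\mu})$. Hence
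\[
\cP=\langle U(F_{t_1})\cup\dots\cup U(F_{t_n})\rangle .
\]
So $\cP$ is also stable under a finite-index subgroup of $\Gamma$.

That subgroup contains $u(e)$ and $v(e)$ for some integer $e\ge1$. Their conjugates by dilations, with their inverses, give all $u(t)$ and $v(t)$ with $t\in\Q^\times$. These generate $\SL_2(\Q)$. Therefore $\cP$ is stable under $\SL_2(\Q)$.

Let $U$ be the span of all $\Gamma$-translates of $F_{t_1},\dots,F_{t_n}$. Then $F\in U$ and $\cP=\langle U\rangle$, so $\cP$ is algebraic over $E_U$.

\emph{Step 2: the adjoint representation.}
Let $G\subset\GL(U)$ be the Zariski closure of $\rho(\Gamma)|_U$, with identity component $G^0$ and Lie algebra $\g$. Each derivation in $\g$ extends uniquely to the algebraic extension $\cP$ of $E_U$. The extension kills $E_0$ and commutes with $\partial$. Conversely, a derivation of $\cP$ with these two properties preserves the solution space $U$, and hence preserves $E_U$. So
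\[
\g=\{E_0\text{-linear derivations of }\cP\text{ that commute with }\partial\}.
\]
By Step 1 and \eqref{chain}, $\SL_2(\Q)$ acts on this space by conjugation. We obtain a representation $\phi:\SL_2(\Q)\to\GL(\g)$ which equals $\Ad\circ\rho$ on $\Gamma$. By Lemma \ref{stein} it is algebraic. Since $\Gamma$ is Zariski dense in $\SL_2$, we have $\Ad(G)=\phi(\SL_2(\C))$. This group is connected, so it equals $\Ad(G^0)$.

\emph{Step 3: lifting.}
Since $\mathfrak{sl}_2$ is semisimple, the map $d\phi:\mathfrak{sl}_2\to\operatorname{ad}\g$ lifts to $\g$. Since $\SL_2$ is simply connected, the lift integrates to an algebraic homomorphism $\psi:\SL_2(\C)\to G^0$ with $\Ad\circ\psi=\phi$.

For $\gamma\in\Gamma$, the element $\chi(\gamma)=\psi(\gamma)^{-1}\rho(\gamma)|_U$ lies in $Z=\ker(\Ad)$, the centralizer of $G^0$ in $G$. It follows that $\chi$ is a homomorphism. The subgroup $Z\cap G^0$ is central and of finite index in $Z$, so $[Z,Z]$ is finite by Schur's theorem. Since $\Gamma^{\rm ab}$ is finite, $\chi(\Gamma)$ is finite. Take $\Gamma'=\ker\chi$.
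\end{proof}

\section{Proof of Theorem \ref{B}}

For large $n$ we have $\Delta^nF\in\cA$, because
\[
(\Delta^nF)\circ\gamma=(c\tau+d)^{12n+k}\,\Delta^n\cdot(F|_k\gamma).
\]
We may then substitute $N\tau$ for $\tau$. Neither operation affects the conclusion, since $E_2(\tau/N)-NE_2(\tau)$ is a congruence modular form. So we assume from now on that
\[
0\neq F\in\cA\cap\Q[[q]],\qquad\log\den_X(F)=o(X).
\]

\subsection*{Step 1: the expansion at the cusp $0$}
Call a power series with algebraic coefficients \emph{geometric} if, for some $C$, both $\den_n$ and all conjugates of its $n$th coefficient are bounded by $C^{n+1}$. A \emph{$G$-function} is a geometric series in $t$ that satisfies a linear differential equation over $\overline\Q(t)$.

We use the theorem of Andr\'e, Chudnovsky and Katz (\cite[\S3]{An2}; see also \cite[\S4.1]{FR}): \emph{every solution near $t=0$ of the minimal differential equation of a $G$-function is a finite $\C$-linear combination of functions $t^e(\log t)^bg(t)$, where $e\in\Q$, $b\in\Z_{\ge0}$ and $g$ is a $G$-function.} Each such $g$ has coefficients in a number field. Expanding in a basis of that field, we may take $g\in\Q[[t]]$.

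Let $t=1/j\in q+q^2\Z[[q]]$, so that $q\in t\Z[[t]]$. As a series in $t$, the function $F$ is geometric. It satisfies a linear differential equation over $\C(t)$, and hence one over $\Q(t)$, since its coefficients are rational. So it is a $G$-function. The function $F(-1/\tau)$ solves the same minimal equation, because $t(-1/\tau)=t(\tau)$.

Apply the theorem to $F(-1/\tau)$, and substitute
\[
t^e=q^e(t/q)^e,\qquad\log t=2\pi i\tau+\log(t/q).
\]
The series $(t/q)^e$, $\log(t/q)$ and $g(t(q))$ are geometric elements of $\Q[[q]]$, and so are their products. For large $y$ we obtain
\begin{equation}\label{exp}
F(-1/\tau)=\sum_{a=1}^s\sum_{b=0}^{b_0}\kappa_a\,(2\pi i\tau)^b\,G_{a,b}(e^{2\pi i\tau/M_0}),
\end{equation}
with $\kappa_a\in\C$ and geometric series $G_{a,b}\in\Q[[u]]$. Here we have discarded any negative powers of $u$. They cancel in the sum, because the left side is bounded on half-strips.

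\subsection*{Step 2: the dilates have finite transcendence degree}
Suppose that $r=s+3$ of the dilates, say $F_\mu(\tau)=F(n_\mu\tau)$, are algebraically independent over $\C(j)$. We check the hypotheses of Proposition \ref{key} with $K=\Q$ and $B$ large.

(H3). Replace $\tau$ by $\tau/n_\mu$ in \eqref{exp}. This gives the required expansion of $F_\mu(-1/\tau)$, with $M=M_0n_1\cdots n_r$ and \emph{the same} constants $\kappa_1,\dots,\kappa_s$.

(H2). The $F_\mu$ lie in a $\Gamma$-stable subspace of $\cA$ of some finite dimension $e$. The vector $(F_1^{\alpha_1}\cdots F_r^{\alpha_r}\circ\gamma)_{|\alpha|=\ell}$ is a fixed polynomial of degree $\ell$ in the $re$ coordinates of the $F_\mu\circ\gamma$. So we may take $\nu=re$.

(H1). Let $|x|\le1$ and $y\le1$. Choose $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\Gamma$ with $\gamma\tau$ in the standard fundamental domain. Then $y\le|c\tau+d|\le1$. Since $|\gamma\tau|\le2\im\gamma\tau$, we also have $|a\tau+b|\le2y/|c\tau+d|\le2$. So the entries of $\gamma$ are $O(1/y)$. By Euclid's algorithm, $\gamma$ is a word of length $O(1/y)$ in the standard generators and their inverses.

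Give the span of $\rho(\Gamma)F$ the supremum norm on the fundamental domain. Then $|F(\tau)|\le\|\rho(\gamma)F\|\le e^{O(1/y)}$, with a constant depending on $F$. Since $F$ is periodic and bounded for $y\ge1$, (H1) follows.

Proposition \ref{key} now gives $\log\den_X(F)\ge\log\den_X(F_1,\dots,F_r)\gg X$ for large $X$, a contradiction. So the dilates have finite transcendence degree, and Proposition \ref{rigid} provides $U$, $\Gamma'$ and $\psi$.

\subsection*{Step 3: $F$ is quasimodular for $\Gamma'$}
The function $F$ is periodic. So it is fixed by $\psi(u(e))$ for some integer $e\ge1$, and hence by the image under $\psi$ of the whole upper unipotent group. Therefore $F=\sum_{n\ge0}F^{(n)}$, where $F^{(n)}\in U$ is zero or a highest weight vector of weight $n$.

The vector $\psi(g)F^{(n)}$ is a homogeneous polynomial of degree $n$ in the first column of $g$, with coefficients in $U$. Take $g=\gamma^{-1}$ with $\gamma\in\Gamma'$. Then $F^{(n)}\circ\gamma$ is such a polynomial in the bottom row $(c,d)$ of $\gamma$. Writing $d=(c\tau+d)-c\tau$, we get
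\[
(F^{(n)}|_n\gamma)(\tau)=\sum_{m=0}^nf_{n,m}(\tau)\Bigl(\frac c{c\tau+d}\Bigr)^m\qquad(\gamma\in\Gamma'),
\]
with $f_{n,m}\in\C[\tau]\cdot U$ independent of $\gamma$. All $\Gamma$-translates of the $f_{n,m}$ grow at most polynomially on half-strips.

This says that $F^{(n)}$ is a holomorphic quasimodular form of weight $n$ on $\Gamma'$. By the structure theorem for quasimodular forms \cite[Proposition 1]{KZ},
\[
F=\sum_{w,m}h_{w,m}E_2^m\ \in\ R':=\bigoplus_{w,m\ge0}M_w(\Gamma')E_2^m .
\]
It remains to show that each $h_{w,m}$ is a congruence form.

\subsection*{Step 4: the $h_{w,m}$ have bounded denominators}
The finite group $\Gamma/\Gamma'$ acts on the ring $R'$ by $hE_2^m\mapsto(h|_w\gamma)E_2^m$. The ring of invariants is $R=\C[E_2,E_4,E_6]$, so $R'$ is integral over $R$. An element of the group that fixes $F$ fixes every $h_{w,m}$. By Galois theory,
\begin{equation}\label{gal}
h_{w,m}\in\operatorname{Frac}(R[F]).
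\end{equation}

We first show that $F$ itself has bounded denominators. It satisfies a monic equation over $R$. Applying a $\Q$-linear projection $\C\to\Q$ to the coefficients gives a monic equation over $\Q[E_2,E_4,E_6]$. So $eF$ is integral over $\Z[[q]]$ for some integer $e\ge1$.

Let $p$ be a prime and $0<\varrho<1$. Since $\log\den_X(F)=o(X)$, the series $F$ converges on the $p$-adic disc of radius $\varrho$. The Gauss norm of that disc is multiplicative and ultrametric, and it is at most $1$ on $\Z[[q]]$. It is therefore at most $1$ on $eF$. Letting $\varrho\to1$ for every $p$, we get $eF\in\Z[[q]]$.

Thus $R[F]$ is contained in the domain $S=\C\otimes_\Z\Z[[q]]\subset\C[[q]]$. This domain is integrally closed. Indeed, $\Q\otimes\Z[[q]]$ is a localization of a unique factorization domain, and normality is preserved by separable extension of the ground field \cite[Ch.~V, \S1.7]{Bo}. By \eqref{gal} and integrality over $R$, each $h_{w,m}$ lies in $S$.

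\subsection*{Step 5: congruence}
Write $h=h_{w,m}$ as a finite sum $\sum c_\mu h_\mu$, with $h_\mu\in\Z[[q]]$ and with $c_\mu\in\C$ linearly independent over $\Q$.

For $\sigma\in\operatorname{Aut}(\C)$, the series $h^\sigma=\sum\sigma(c_\mu)h_\mu$ is again a weakly holomorphic form of weight $w$ for a finite-index subgroup. To see this, let $\theta=\sum_{n\in\Z} q^{n^2/2}$, which has no zeros on $\HH$, and let $\lambda$ be the modular lambda function. A series $h$ is such a form exactly when $h/\theta^{2w}$ is an algebraic function of $\lambda$ with no poles or branching outside $\lambda=0,1,\infty$. This condition is preserved by $\sigma$, since $\theta$ and $\lambda$ have rational coefficients.

The vectors $(\sigma c_\mu)_\mu$ span the whole coordinate space. Otherwise their annihilator, being stable under $\operatorname{Aut}(\C)$, would contain a nonzero rational vector. So each $h_\mu$ is a linear combination of finitely many $h^\sigma$, and is modular of weight $w$ for a finite-index subgroup. It has integer coefficients, so it is a congruence form by the theorem of \cite{CDT} stated in \S1.2. Hence $h$ is a congruence form. \qed

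\section{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{mag}]
We may assume $f\ne0$. The series $F=N\sum_{n\ne0}(a_n/n)q^{n/N}$ has integer coefficients and satisfies $DF=f$. It extends meromorphically to $\HH$, because $f$ has no residues. We have $D(F\circ\gamma)=(c\tau+d)^{k-2}f|_k\gamma$. So the functions $F\circ\gamma$ span a finite-dimensional space and grow at most exponentially as $y\to\infty$.

The function $f^{12}/\Delta^k$ is algebraic over $\C(j)$ and has rational coefficients, so it is algebraic over $\Q(j)$. Hence the poles of $f$ lie over finitely many algebraic values of $j$, and $Q(j)F$ is holomorphic on $\HH$ for some nonzero $Q\in\Z[j]$. By Theorem \ref{B}, $F$ is a polynomial in $E_2$ whose coefficients are sums of meromorphic modular forms. Since $D$ raises weights by $2$, the component $F_0$ of $F$ of weight $w=k-2$ satisfies $DF_0=f$.

If $h$ is modular of weight $v$, then
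\[
D(hE_2^m)=\frac{v+m}{12}\,hE_2^{m+1}+(\text{terms of lower degree in }E_2).
\]
So if a nonzero quasimodular form of weight $w$ has a modular derivative, its leading term is $hE_2^w$ with $h$ of weight $-w$. Take this $h$ for $F_0$. By the same formula, $D^wh$ has leading term $c_0hE_2^w$ with $c_0\ne0$. Its derivative is modular by Bol's identity. Then $F_0-c_0^{-1}D^wh$ has a modular derivative and no term in $E_2^w$, so it vanishes.

Thus $f=D^{k-1}(h/c_0)$. By Bol's identity we may average $h$ over cosets to make it modular for the group of $f$. If $f$ is holomorphic on $\HH$ and at the cusps, then so is $h$. As $h$ has weight at most $0$, it is then constant, which contradicts $f\neq0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cy}]
By \cite{GY}, there is a newform of weight $4$ with integer coefficients such that $a_p$ is the trace of Frobenius on $H^3_{\text{\'et}}$ for almost all $p$. The groups $H^1$ and $H^5$ vanish, and $H^2$ is spanned by divisor classes. The Lefschetz formula and Poincar\'e duality give $\#Y_p(\mathbb F_p)\equiv1-a_p\pmod p$.

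Fulton's trace formula \cite{Fu} expresses the same count modulo $p$ as the alternating sum of the traces of Frobenius on the groups $H^n(Y_p,\mathcal O)$. For almost all $p$ only $n=0$ and $n=3$ contribute. So Frobenius acts on the line $H^3(Y_p,\mathcal O)$ by $a_p$ modulo $p$. Now apply Theorem \ref{A}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{voa}]
Miyamoto \cite{Miy} proved that the central charge and the conformal weights are rational. So each character lies in $\Z((q^{1/N}))$ for some $N$. He also proved that the characters lie in a finite-dimensional $\Gamma$-stable space of holomorphic functions, the generalized characters, which are polynomials in $\tau$ with $q$-series coefficients. So Theorem \ref{B} applies with $k=0$.

A monic modular linear differential equation of weight $k$ has no singularities on $\HH$ and has a regular singularity at $q=0$. Its solution space is finite-dimensional and stable under the weight $k$ action of $\Gamma$. So Theorem \ref{B} applies again.
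\end{proof}

\end{document}
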